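\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\d{\partial}
\def\e{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Scal}{Scal}


\begin{document}

\title{The Heegaard genus of a closed hyperbolic 3-manifold is linearly bounded by its rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed orientable hyperbolic 3-manifold whose fundamental group is generated by $r$ elements has a Heegaard splitting of genus at most $Cr$, where $C$ is a universal constant. No hypothesis is made on the injectivity radius or on incompressible surfaces. Hence the ratio of genus to rank is bounded, and the rank gradient of a sequence of coverings vanishes exactly when its Heegaard gradient does. In particular, a cyclic presentation of the group with $n$ generators, geometric or not, forces a Heegaard diagram of genus at most $Cn$.\\
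\\ {\it Mathematics Subject Classification 2020:} Primary 57K32, 57K30; Secondary 20F05, 20E08, 53C42.\\
{\it Keywords:} Heegaard genus, rank, hyperbolic 3-manifolds, convex cores, simplicial volume, cyclically presented groups.
\end{abstract}

\section{Introduction}

A Heegaard diagram of genus $n$ yields a presentation of the fundamental group with $n$ generators, and one would like to know how much of the diagram the group remembers. Dunwoody \cite{D} studied this for cyclic presentations. By \cite{GM} and \cite{CM}, the manifolds defined by his diagrams are precisely the strongly-cyclic branched coverings of $(1,1)$-knots. There the presentation comes from a diagram by construction.

For arbitrary presentations, Waldhausen asked whether the rank $r(M)$ of $\pi_1(M)$ equals the Heegaard genus $g(M)$. It does not: there are Seifert counterexamples \cite{BZ}, and the difference is unbounded for graph manifolds \cite{SW} and for hyperbolic manifolds \cite{Li}. This leaves the question whether $g(M)/r(M)$ is bounded (see \cite{AN,Li}). Biringer and Souto \cite{BS} bounded the genus of a hyperbolic manifold in terms of its rank and a lower bound on its injectivity radius. Zevenbergen \cite{Z} treated arithmetic manifolds of bounded rank, and records as open whether any function of the rank bounds the genus.

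In this paper we show that $g(M)\le C\,r(M)$ for all closed orientable hyperbolic 3-manifolds. We do not compute $C$; by \cite{Li} it is greater than one.

The proof enlarges a submanifold of $M$ step by step. Each step takes a submanifold of least simplicial volume in which some of the remaining generators satisfy a relation. We show that the convex hull of these generators nearly fills it before the relation appears. The number of handles needed is then controlled by the number of generators used and by the change of Euler characteristic, however large the genus of the boundary may be.

Several ideas are borrowed. Folding of generating sets comes from \cite{BF,W}, and Perelman's volume estimate is used as in \cite{AST}. Wrapping surfaces around geodesics goes back to \cite{CG}. Lemma \ref{hull} adapts an argument of Kleiner \cite{Kl} (see also the appendix of \cite{Ag}), and conformal changes related to the one used there appear in \cite{Sha,Y}. We refer to \cite{JS} for characteristic submanifolds, to \cite{Mo} for hyperbolization and geometric finiteness, and to \cite{Ma} for sets of finite perimeter.

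\section{Bodies and generating systems}

Throughout, $M$ is a closed orientable hyperbolic 3-manifold. The letters $C,c$ denote positive universal constants, and $x\lesssim y$ means $x\le Cy$. Cyclic groups may be trivial. We put $\chi(N,F)=\chi(N)-\chi(F)$.

For a compact 3-manifold $N$ and a surface $F\subset\d N$, let $m(N,F)$ be the least number of 2-handles in a handle decomposition of $N$ built on $F\times I$. Dually, it is the least number of 1-handles in a decomposition built on $\d N-F$. We put $m(N)=m(N,\emptyset)$, so that $m(M)=g(M)$.

We use the following known results.

\begin{itemize}
\item[(A)] Cutting $N$ along a disc whose boundary lies in $F$, or misses $F$, does not increase $m(N,F)$. This follows from Haken's lemma, for instance in the form of \cite{Sc}.

\item[(B)] Let $v(N)$ be half the simplicial volume of the double of $N$, normalized so that $v$ is the volume for hyperbolic manifolds with geodesic boundary. The values of $v$ are well ordered. Simplicial volume is additive under connected sums and under gluing along incompressible tori, is subadditive under any gluing along tori, and does not increase under Dehn filling. If $E$ has a complete metric of finite volume, hyperbolic in the cusps, and $\d E$ is mean-convex, then
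$$v(E)\le\int_E(\Scal_-/6)^{3/2}.$$
This is Perelman's estimate \cite[\S93]{KL} for the double, smoothed as in \cite{AST}, with the cusps closed by long fillings.

\item[(C)] In an infinite sequence of epimorphisms between groups of compact 3-manifolds, all but finitely many are isomorphisms \cite{GHL}.

\item[(D)] Let a group of rank $r$ act minimally and $k$-acylindrically on a tree. If the quotient graph of groups has no vertex of valence two with both edge maps onto, then it has at most $(2k+1)r$ edges \cite{W}.
\end{itemize}

\begin{lemma}\label{access}
Let a group be generated by $n$ finitely generated torsion-free subgroups and $h$ further elements. Suppose that it acts minimally and $k$-acylindrically on a tree, with these subgroups elliptic. Then at most $C(k)(h+n)$ orbits of edges have non-trivial stabilizer.
\end{lemma}
\begin{proof}
Embed each subgroup malnormally in a 2-generator group, by small cancellation, and amalgamate. The new group has rank at most $h+2n$, and acts $k$-acylindrically on a tree with the same edge orbits. Collapse the edges with trivial stabilizer. A chain of vertices of valence two with surjective edge maps now has length at most $k$, and (D) applies.
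\end{proof}

A {\it body\/} is a compact submanifold $K\subset M$, possibly empty or disconnected, whose boundary is incompressible in $M$ and contains no sphere. A {\it generating system\/} on $K$ is a connected complex $X=K\cup\Gamma$, where $\Gamma$ is a finite graph, with a $\pi_1$-surjective map to $M$ extending the inclusion. We put $\rho(X)=\chi(K)-\chi(X)\ge0$. The empty body has a generating system with $\rho=r(M)-1$.

Let $N\supset K$ be a submanifold with no sphere or torus in its boundary. Compress $\d N$ in $M$ along discs missing $K$, filling in balls and discarding components with cyclic group, until a body $K'\supset K$ is reached. A compression of a component of genus at least two increases $\chi$ by one and creates at most two tori. So, by (A),
\begin{equation}\label{compress}
m(K')\le m(N)+3\,(\chi(K')-\chi(N)),\qquad \chi(K')\ge\chi(N).
\end{equation}

Let $a(K)$ be the largest number of disjoint essential annuli in $K$ whose cores are pairwise non-commensurable up to conjugacy in $K$.

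\begin{lemma}\label{annuli}
If $K\subset K'$ are bodies and $K'$ is generated by $K$ and a graph with $h$ edges, then $a(K')\le a(K)+Ch$.
\end{lemma}
\begin{proof}
Put a maximal family for $K'$ in minimal position with $\d K$. Each annulus meeting $K$ contains an essential annulus of $K$, so at most $a(K)$ of them meet $K$. The others define an acylindrical splitting in which $K$ is elliptic, and Lemma \ref{access} applies to each component of $K'$ that meets the graph.
\end{proof}

Suppose that
\begin{itemize}
\item[(R1)] $M-K$ contains no essential $I$-bundle of negative Euler characteristic.
\end{itemize}
Then the characteristic submanifold of $M-K$ consists of solid tori, which meet $\d K$ along disjoint curves. A {\it link\/} is an essential annulus of $K$ with both boundary components among these curves. Two links are regarded as equal if their cores are commensurable up to conjugacy in $K$. We call $K$ {\it reduced\/} if it satisfies (R1) and
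\begin{itemize}
\item[(R2)] none of these solid tori meets two different links.
\end{itemize}
Centralizers in $\pi_1(M)$ are cyclic. So, if $K$ is reduced, a non-trivial element fixes a subtree of universally bounded diameter in the Bass--Serre tree of $\d K$.

\section{Main result}

\begin{theorem}\label{main}
There is a constant $C$ such that $g(M)\le C\,r(M)$ for every closed orientable hyperbolic 3-manifold $M$.
\end{theorem}

The inductive step is the following, in which $C_0$ is a universal constant.

\begin{proposition}\label{step}
Let $K\ne M$ be a reduced body, and let $X$ be a generating system on $K$ with $\rho(X)$ minimal. Then there are an integer $j\ge1$, a body $K'$ and a generating system $X'$ on $K'$ such that $\rho(X')\le\rho(X)-j$ and, with $s=\chi(K')-\chi(K)+C_0j$,
$$s\ge1,\qquad m(K')-m(K)\lesssim s,\qquad a(K')-a(K)\lesssim s.$$
\end{proposition}

\noindent{\it Proof of Theorem \ref{main}.}
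Put $\Phi=C_0B\rho(X)-B\chi(K)+4a(K)\ge0$, where $B$ is a large constant and $\rho(X)$ is minimal. For each body $K\neq M$ we find a body $K'$ such that $\Phi$ drops by at least $1$, and by at least $m(K')-m(K)$. Starting from $K=\emptyset$, this gives $m(M)\le C_0B(r(M)-1)$.

If $K$ is reduced, use Proposition \ref{step}.

If (R1) fails, add the $I$-bundle to $K$ and compress. Then $\sigma=\chi(K')-\chi(K)\ge1$ and $\rho$ does not increase. Both $m$ and $a$ increase by at most $C\sigma$, by (\ref{compress}) and Lemma \ref{annuli}.

If (R2) fails, add an annulus of $M-K$ joining two different links $A_1,A_2$, and compress. If $\chi$ increases, conclude as before. Otherwise $K'-K$ is a solid torus, and $m(K')\le m(K)+3$. Consider a maximal family of annuli in $K'$. At most one has core commensurable with that of the solid torus. The others can be isotoped into $K$. Their boundaries then miss one end of each $A_i$, so they can be made disjoint from $A_1$ and $A_2$. For the same reason $A_1$ and $A_2$ can be made disjoint. Hence $a(K')\le a(K)-1$.
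\hfill$\square$

\begin{corollary}
Let $M$ be a closed orientable hyperbolic 3-manifold.
\begin{itemize}
\item[\rm(1)] If $M_i\to M$ are coverings of degrees $d_i$, then $r(M_i)/d_i\to0$ if and only if $g(M_i)/d_i\to0$.
\item[\rm(2)] If a closed orientable 3-manifold $M'$ maps to $M$ with degree one, then $g(M)\le C\,g(M')$.
\item[\rm(3)] If $\pi_1(M)$ has a cyclic presentation with $n$ generators, then $M$ has a Heegaard diagram of genus at most $Cn$.
\end{itemize}
\end{corollary}
\begin{proof}
Apply Theorem \ref{main}, together with $r\le g$ and the fact that maps of degree one are $\pi_1$-surjective.
\end{proof}

We now state the geometric part of the proof of Proposition \ref{step}. Let $G$ be a hyperbolic 3-manifold of finite volume, possibly disconnected, with totally geodesic (possibly empty) boundary and with all cusps of rank one. Let $F_G$ be a union of components of $\d G$. Attach Fuchsian ends to $G$, and let $G_\e$ be the $\e$-neighbourhood of $G$. Here $\e$ is very small, depending on $G$. Let $B_0$ be the union of the part of $G_\e$ beyond $F_G$ and of cusp neighbourhoods with total boundary area and volume less than $1$, with corners rounded.

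A closed set $U$ with $B_0\subset U\subset G_\e$ is {\it admissible}. It is {\it small\/} if it can be deformed, rel $B_0$, into the union of a graph and an admissible submanifold $E$ with $v(E)<\vol(G)$. Admissible subsets of small sets are small.

A {\it skeleton\/} is a finite union $Z$ of geodesics and geodesic triangles in $G$, where cusp points are allowed as vertices. Fix $j\ge1$. An admissible domain $U$ {\it spans\/} $Z$ if $Z\cup F_G$ lies in its interior, and there are finitely many subgroups $H_v$ of the groups of components of $U$ with the following properties.
\begin{itemize}
\item[(S1)] $H_v=\pi_1(F_v\cup\Gamma_v)$, where $F_v$ is a union of components of $F_G$, mapped by inclusion, and $\Gamma_v$ is a graph. Each component of $F_G$ occurs in exactly one $F_v$.
\item[(S2)] $H_v$ comes with finitely many {\it marks}, which are points or cusp points of $\widetilde U$. The total number of marks and of edges of the $\Gamma_v$ is $\lesssim j$.
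\item[(S3)] Each triangle of $Z$ lifts to the convex hull of the limit set of some $H_v$ and the orbits of its marks. This holds for any complete negatively curved metric on the interior of $U$ that is the hyperbolic one near $Z\cup F_G$.
\end{itemize}

\begin{proposition}\label{guts}
Let $Z_0\subset\dots\subset Z_n$ be skeleta, each having at most one more triangle than the previous one. Suppose that $G_\e$ spans $Z_0$, that every small domain with $Z_i\cup F_G$ in its interior spans $Z_i$, and that no small domain contains $Z_n$ in its interior. Let $b$ be the number of cusps of $G$ with both sides in $F_G$. Then
$$m(G,F_G)+b\lesssim\chi(G,F_G)+Cj.$$
In particular $\chi(G,F_G)\ge-Cj$.
\end{proposition}

Here $m$ refers to $G$ with its cusps truncated. The proof is given in Section \ref{geom}.

\medskip

\noindent{\it Proof of Proposition \ref{step}.}
Put $F=\d K$. We allow $X$ to vary among the generating systems with minimal $\rho$. A {\it subsystem\/} is a subcomplex $Y=K\cup\Gamma_0$ of $X$ no component of which is homotopy equivalent to a point or a circle. Put $j(Y)=\chi(K)-\chi(Y)$. Since $\rho$ is minimal, no cycle of $\Gamma$ is trivial in $M$, and no component of $Y$ has cyclic image in $\pi_1(M)$.

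Let $N\subset M$ be a compact submanifold containing $K$ in its interior, and suppose that $Y\to M$ has been homotoped into $N$, rel $K$. We call $N$ {\it active\/} if the group $H$ of some component of $Y$ satisfies one of the following:
\begin{itemize}
\item[(a)] $H\to\pi_1(N)$ is not injective;
\item[(b)] a finitely generated non-cyclic subgroup $L\le H$ is conjugate into a component of $K$ in $\pi_1(N)$, but not in $H$.
\end{itemize}
Activity is preserved by maps that fix $K$. The manifold $M$ is active for $Y=X$, since $\pi_1(M)$ is freely indecomposable and $K\ne M$. Choose an active pair $(Y,N)$ with $j=j(Y)\ge1$ minimal, and then with $v(N-K)$ minimal.

\medskip
\noindent{\it Step 1: simplifying $N$.}
Let $\Delta$ be a compressing disc of any manifold which is active for $Y$, with $\Delta\cap K=\emptyset$. Fold $Y$ over the free splitting defined by $\Delta$, until a vertex group fails to inject or no fold remains. This changes $Y$ by a homotopy equivalence rel $K$, and produces an active subsystem in the complement of $\Delta$. If the new $Y$ still met $\Delta$, this subsystem would have smaller $j$. So $Y$ can be homotoped off $\Delta$, and cutting along $\Delta$ preserves activity.

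Spheres in $N$ bound balls in $M$, which we add to $N$. A torus incompressible in $N$ either bounds a solid torus in $M$, or bounds a knot exterior in a ball missing $K$. In the first case add the solid torus to $N$. In the second, apply the map $M\to M$, supported in the ball, which collapses the knot exterior to a solid torus and re-embeds its complement; then add that solid torus. By (B), none of these operations increases $v(N-K)$, and by (C) they terminate. So we may assume that $N$ is irreducible and $\d$-irreducible, and that its groups contain no $\mathbb Z^2$.

Finally, suppose that cutting $N$ along an essential annulus disjoint from $K$ leaves an active manifold. Then cut along it, and along any new compressing discs. This does not increase $v(N-K)$, and it terminates by Haken finiteness.

\medskip
\noindent{\it Step 2: the characteristic submanifold.}
Write $N-K=G\cup\Sigma$, where $\Sigma$ is the characteristic submanifold. It consists of solid tori and of $I$-bundles with $\chi<0$. We insert solid tori so that every frontier annulus lies on one of them. By hyperbolization, $G$ is a manifold of the kind described before Proposition \ref{guts}, with cusps at its frontier annuli. We have $\vol(G)=v(N-K)$, and we put $F_G=F\cap G$. By (R1), each $I$-bundle is either a product from $F$ to $\d N$ or is disjoint from $F$. Let $J$ be the union of those disjoint from $F$.

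Build $N$ from $K$ by attaching the products, then $G$, then $J$, and then the solid tori. The products need no handles, and $J$ needs $\lesssim|\chi(J)|$ 2-handles, plus one for each component. A solid torus meeting $\d N$ in $p\ge1$ annuli is attached along $p$ annuli. It needs at most $p$ 2-handles, and none if $p=1$ and the annulus is longitudinal. A solid torus with $p=0$ needs one 2-handle, and is adjacent to one of the $b$ cusps.

Let $\mathcal A$ consist of the attaching annuli of the solid tori with $p\geq1$ that need 2-handles, pushed into these solid tori, together with the vertical annuli over a maximal system of curves in the base of $J$. These annuli are essential in $N$ and disjoint from $K$.

The splitting along $\mathcal A$ is $k$-acylindrical for a universal $k$. Indeed, an element fixing a long segment gives an annulus that runs alternately through essential annuli of $K$ and through annuli of $N-K$ with both ends on $F$. The latter are essential in $M-K$, since otherwise $\pi_1(N)$ would contain $\mathbb Z^2$. As $K$ is reduced, the length is bounded.

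Let $A\in\mathcal A$, and consider the minimal subtrees of the images of the groups of $Y$. Some edge over $A$ in one of them has non-trivial stabilizer. Otherwise $Y$ would lift to the manifold obtained by cutting $N$ along $A$ and adding 1-handles, and this manifold would be active, contrary to Step 1. So Lemma \ref{access} gives $|\mathcal A|\lesssim j$. Hence $|\chi(J)|\lesssim j$ and
\begin{equation}\label{cost}
m(N,K)\le m(G,F_G)+b+Cj,\qquad |\chi(N)-\chi(K)-\chi(G,F_G)|\lesssim j,
\end{equation}
where $m(N,K)$ counts the 2-handles attached to $K$.

\medskip
\noindent{\it Step 3: folding.}
For an admissible domain $U$, let $N_U$ be obtained from $N$ by replacing $G$ with $U$, the part beyond $F_G$ being omitted. By (B) and the minimality of $v(N-K)$, {\it if $U$ is small then $N_U$ is not active.} We now construct the skeleta.

We treat all components of $Y$ together. The preimage of $F$ in $Y$ gives an $H$-tree with a morphism to the Bass--Serre tree of $N$ along $F$. Its vertices are {\it inner\/} (over $K$) or {\it outer\/} (over $N-K$). The vertices and edges that come from $K$ and $F$ themselves are {\it principal}. The other edges have trivial stabilizer.

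Fold this tree as in \cite{BF}, deleting hanging edges with trivial stabilizer. Always give priority to folds of a non-principal edge onto a principal one. Call a vertex {\it active\/} if its stabilizer satisfies (a) or (b) within the corresponding piece of $N$; for an outer vertex, (b) refers to conjugacy into $F$. Finitely many folds make a given kernel element, or the group $L$, elliptic. So an active vertex appears, and we stop at the first tree that has one.

As long as no inner vertex is active, non-principal edges have cyclic stabilizers. To see this, suppose that a fold at a vertex $u$ creates a first such edge with non-cyclic stabilizer $L'$. Then $L'$ fixes a principal inner vertex, joined to $u$ by principal edges. Hence the folded edges have the same image as a principal edge at $u$; when $u$ is outer this uses (R1). This contradicts the priority rule. It follows that non-principal inner vertices also have cyclic stabilizers.

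A path in $N-K$ can be {\it straightened}: make its intersection with the frontier annuli minimal, and replace its arcs in $G$ by geodesics, with endpoints on annuli replaced by cusp points. The straightening of a path in $F$ stays in $F\cup\Sigma$. Three straightened paths that bound a triangle span at most one geodesic triangle in $G$, together with geodesics.

Realize the last tree without active vertices by a graph of spaces mapping to $N$. Each outer vertex space consists of its principal components of $F$, a graph, and 2-cells expressing the generators of the edge groups. Put a base point on $F$ for each edge. If the edge group is infinite cyclic, choose this point on its straightened axis. Straighten the graphs, and fill the 2-cells by fans of straightened triangles. The part lying in $G$ is a skeleton $Z_0$. If the first tree is already active, $Z_0$ is just the straightened graph. There are two cases.

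If some inner vertex of the last tree is active, the last fold took place at an outer vertex. It is given by a path between base points which is homotopic into $F$. Add to $Z_0$ a fan for this homotopy, and put $n=0$.

Otherwise the last fold enlarged an outer vertex space by a path in $F$, and that vertex is active. Choose a fan that fills a kernel element. In case (b), choose instead fans that homotope the generators of $L$ into $F$, using one more base point. Add the triangles one at a time, obtaining $Z_1,\dots,Z_n$.

In both cases $Y$ maps to $N_U$ whenever $U\supset Z_0$, and $N_U$ is active whenever $U\supset Z_n$. So no small domain contains $Z_n$ in its interior.

Now let $U\supset Z_i$ be small. The outer vertex groups inject in $\pi_1(N_U-K)$. Let each act on the Bass--Serre tree of the frontier annuli, and take the smallest invariant subtree containing the base points. Let $H_v$ be the vertex groups over $U$. Mark each with the cusp points of its edges with trivial stabilizer, with the base points of the edges over $F$ with trivial stabilizer, and with the at most three extra base points used in the last fold and in the fans.

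The remaining cusp points are parabolic fixed points of $H_v$, and the remaining base points lie on axes or on principal components of $F$. This gives (S3). Every $H_v$ is a subgroup of the free product $H$, and non-principal edge groups are cyclic. So Kurosh's theorem gives (S1), with $F_v$ the principal part of $F$ at $v$.

For (S2), give each vertex $v$ of these subtrees, and each non-principal inner vertex, the weight
$$\chi(F_v)-\chi(H_v)+\tfrac12\,\#\{\hbox{edges at $v$ with trivial stabilizer, of either kind}\}.$$
An extra base point counts as such an edge. The weights are non-negative half-integers. By additivity of the Euler characteristic, their sum over the orbits is at most $j+2$. A non-principal vertex of weight zero has either trivial group and two marks, or cyclic group and no marks. It carries no triangle, and we discard it. For every other vertex the number of marks and edges is at most a constant times the weight. Thus $U$ spans $Z_i$.

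The same argument, applied to the last tree without active vertices, shows that $G_\e$ spans $Z_0$. If the first tree is active, use the groups of $F_G$ alone.

\medskip
\noindent{\it Step 4: conclusion.}
Proposition \ref{guts} and (\ref{cost}) give
$$m(N,K)\lesssim\chi(N)-\chi(K)+Cj,\qquad \chi(N)-\chi(K)\ge-Cj.$$
Compress $N$ to a body $K'$. By Step 1, $Y$ maps to $K'$. So the edges of $\Gamma-\Gamma_0$ give a generating system $X'$ on $K'$ with $\rho(X')\le\rho(X)-j$. For $C_0$ large, (\ref{compress}) gives $s\ge j$ and $m(K')-m(K)\lesssim s$.

Counting handles by the Euler characteristic, $N$ is generated by $K$ and a graph with $\lesssim s$ edges. The same then holds for $K'$, whose groups are quotients of those of $N$, up to free factors. Lemma \ref{annuli} gives $a(K')-a(K)\lesssim s$.
\hfill$\square$

\section{Convex hulls and handles}\label{geom}

In this section we prove Proposition \ref{guts}, writing $F$ for $F_G$. The {\it depth\/} $d$ is the distance from $\d G$ in $G$, and is $0$ outside $G$. Perimeters are taken in the complete extension of $G$, so that $\Per(G)=\area(\d G)=-4\pi\chi(G)$. Mean curvature is the sum of the principal curvatures, and is positive for balls.

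Remove from the double of $G$ its cusps and the Margulis tubes of its geodesics shorter than a small universal constant. These meet $G$ in {\it thin parts\/} of four kinds: cusps, interior tubes, half-tubes about closed geodesics of $\d G$, and {\it slabs\/} about short common perpendiculars of two boundary planes. The frontier of a thin part is its {\it wall}.

Choose small universal constants $\tau\gg\delta\gg\lambda,\eta$. Let $G_1$ be the set of points outside the thin parts with $d\ge3\delta$. It has bounded geometry, so it has a triangulation that is uniformly bilipschitz to the standard one \cite{Bo2}, with constants independent of $\tau$ and $\delta$. For each tetrahedron $\sigma$, fix a neighbourhood $\Omega_\sigma\subset\{d\ge2\delta\}$, uniformly bilipschitz to a ball, containing all points of that depth within $\tau$ of $\sigma$. Fix a smooth function $0\le\psi\le1$ with bounded derivatives, equal to $0$ on $\{d\le\delta\}$ and to $1$ on $\{d\ge2\delta\}$.

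We shall minimize a perimeter, possibly with a conformal weight or a bounded volume term, among the subsets of $G_\e$ containing an admissible obstacle. All obstacles satisfy an interior ball condition. We use the standard theory of this problem (see \cite{Ma,Ca} and \cite[Theorem 1.3]{HI}):
\begin{itemize}
\item[(E1)] A minimizer exists and has $C^{1,1}$ boundary. Its mean curvature is at least the prescribed one, since $G_\e$ is convex. Where the radius of the interior balls is bounded below, the boundary has uniform $C^{1,1}$ bounds and a uniform tubular neighbourhood.
\item[(E2)] Let $Q$ be the complement of a minimizer, and let $x\in\overline Q$ and $t\le1$. If a component of $Q\cap B(x,t)$ has $x$ in its closure and lies in $G_\e$, then its volume, in the universal cover, is at least $ct^3$.
\end{itemize}
Such boundaries can be smoothed with an arbitrarily small loss in mean curvature, so (B) applies to them.

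\begin{lemma}\label{hull}
Let $U$ span $Z$, and suppose that $\d U$ has mean curvature at least $-\lambda\psi$. Then there is a local isometry $\pi:W\to U$ from a 3-manifold whose components have the groups $H_v$. The surface $F$ lifts to the interior of $W$, and $\pi(W)\cup B_0$ contains the triangles of $Z$ in its interior. The immersed surface $S=\d W$ satisfies
$$\area(S)-\frac{\lambda^2}4\int_S\psi^2\le-4\pi\chi(F)+Cj.$$
\end{lemma}
\begin{proof}
We may assume that $\d U$ is smooth, at the cost of an arbitrarily small error. Let $t$ be the distance from $\d U$, and let $\Lambda$ bound the principal curvatures of its level surfaces on a thin collar. Put $u(t)=\beta(t)e^{-\Lambda t}/t$, where $\beta$ is a non-increasing cut-off function equal to $1$ near $0$. Then $-u'\ge\Lambda u+u^2$. Let $\phi=\int_t^\infty u$, and multiply the metric by $e^{2\phi}$.

Let $P$ be a plane whose unit normal $\nu$ makes an angle $\theta$ with $\nabla t$, and let $h$ be the mean curvature of the level surface. The new sectional curvature $K'$ satisfies
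\begin{align*}
-e^{2\phi}K'(P)&=1+\tr_P\Hess\phi+(\d_\nu\phi)^2\\
&\ge1+(-u'-\Lambda u)\sin^2\theta+uh+u^2\cos^2\theta\\
&\ge 1+uh+u^2\ \ge\ 1-\lambda^2\psi^2/4,
\end{align*}
again up to an arbitrarily small error. The new metric is complete and is unchanged near $Z\cup F$. Since $e^{-\phi}$ is a defining function for $\d U$, its curvature is pinched, say $-k^2\le K'<0$.

The pared manifold $U$ is hyperbolizable with infinite volume. By Thurston's theorem its finitely generated subgroups are geometrically finite \cite{Mo}, and so they are geometrically finite for the new metric as well \cite{Bo1}.

Replace each marked point by a tiny ball. Replace each marked cusp point by a tiny ball, far out in the cusp, that meets the finitely many relevant rays of $Z$. Let $\mathcal C$ be the smallest closed convex $H_v$-invariant set containing these balls, or the convex hull of the limit set if there are none. Let $W_s$ be the quotient of its $s$-neighbourhood. The boundary of $W_s$ is convex and $C^{1,1}$, with principal curvatures $0\le\kappa_1\le\kappa_2$ and with cusp ends of finite area. By Gauss--Bonnet,
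$$\int_{\d W_s}(-K')=-4\pi\chi(H_v)+\int_{\d W_s}\kappa_1\kappa_2.$$
The points whose nearest point in $\mathcal C$ lies in a marked ball contribute at most $5\pi$ for each mark.

At almost every other point $y$, we claim that $\kappa_1\le2k^2s$ when $s$ is small. Suppose not, and let $x\in\mathcal C$ be nearest to $y$. Take a smooth surface supporting $W_s$ strictly at $y$, with both curvatures equal to $2k^2s$ there, and let $w$ be the signed distance from it. By the Riccati equation, the level surface of $w$ through $x$ is strictly convex. So $e^w$ is strictly convex near $x$, and its restriction to $\mathcal C$ has a strict local maximum at $x$. Cutting off the orbit of a small cap at $x$ leaves a smaller convex invariant set, a contradiction.

The remaining contribution is therefore at most $2k^2s\int(\kappa_1+\kappa_2)$. The last integral is the derivative of $\area(\d W_s)$, so it is integrable in $s$ near $0$. Hence this contribution tends to $0$ along a sequence $s\to0$. Let $W$ be the disjoint union of suitable $W_s$, one for each $v$. The statement follows from (S1)--(S3).
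\end{proof}

The next two lemmas show that a set which is not small, and has nearly the least possible perimeter, nearly fills $G$.

\begin{lemma}\label{deep}
If $E$ is an admissible $C^{1,1}$ domain which is not small, then
$$\Per(E)\ge\area(\d G)-1+c\Per(E;\{d\ge\delta\}).$$
The constant $c$ does not depend on $\lambda$.
\end{lemma}
\begin{proof}
Let $f$ be a function with values in $[-\lambda_1,0]$ and $C^2$ norm at most $C\lambda_1$, equal to $-\lambda_1$ on $\{d\ge\delta\}$ and to $0$ on $\{d\le\delta/2\}$. Let $E'\supset E$ minimize $\int_{\d E'}e^{2f}$. Then $E'$ is not small, and it is mean-convex for the metric multiplied by $e^{2f}$.

Cut $f$ off outside the $\delta/5$-neighbourhood of $\d E'\cap\{d\ge\delta/2\}$, leaving it unchanged near $\d E'$. This preserves mean-convexity. By (E2), the support of the new function has volume at most $C\vol(G-E')$. On this support $(\Scal_-/6)^{3/2}$, multiplied by the conformal volume factor, is at most $1+C\lambda_1$. So (B) gives
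$$\vol(G)\le v(E')\le\vol(G_\e)-(1-C\lambda_1)\vol(G-E').$$
For a small universal $\lambda_1$, it follows that $E'\to G$ in measure as $\e\to0$, uniformly in $E$. By lower semicontinuity, $\int_{\d E'}e^{2f}\ge\area(\d G)-1$ once $\e$ is small. The same then holds for $E$.
\end{proof}

\begin{lemma}\label{full}
Let $U$ be a minimizer as in {\rm(E1)} which is not small, with $\Per(U)\le\area(\d G)+e$ and $e\ge1$. Then $U$ contains all but $Ce$ tetrahedra of $G_1$.
\end{lemma}
\begin{proof}
By Lemma \ref{deep}, $\Per(U;\Omega_\sigma)<\eta$ for all but $Ce$ tetrahedra. For each of these, the relative isoperimetric inequality shows that $U$ is either nearly all of $\Omega_\sigma$ or nearly none of it. In the first case $U$ contains the $\delta/2$-neighbourhood of $\sigma$, by (E2). Let $R$ be the union of the tetrahedra of the second kind. We must bound their number.

Apply the Federer--Fleming deformation to $U\cap R$. That is, project it radially in each tetrahedron from a suitable point outside $U$. The image has area at most $C\Per(U;\sigma)$, so it covers no face. Then project it to the edges in each face interior to $R$. Thus $U$ deforms into the union of a graph, the set $U-R$, and a subset of $\d R$ of area $\lesssim e$.

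Let $O$ be the union of the last two sets, slightly thickened, with the $\delta/2$-neighbourhoods of all tetrahedra not in $R$. Then $O$ is not small, and $\Per(O)\le\area(\d G)+Ce$. Inside $G_1$, at distance more than $\delta$ from $\d G_1$, it is a union of balls of radius $\delta/2$.

Choose a smooth function $0\le\psi_1\le1$, supported in $G_1$ at distance at least $3\delta$ from $\d G_1$, with integral at least $c$ over each tetrahedron. Let $E\supset O$ minimize $\Per(E)+\int_E\psi_1$. Lemma \ref{deep} gives
$$\Per(E;\{d\ge\delta\})+\int_{E-O}\psi_1\lesssim e.$$
The mean curvature of $\d E$ is at least $-\psi_1$, and $\d E$ is uniformly $C^{1,1}$ near the support of $\psi_1$. Let $f$ be the signed distance from $\d E$, cut off to a uniform tubular neighbourhood of that part of $\d E$. Multiplying the metric by $e^{2f}$ makes $\d E$ mean-convex. The curvature stays bounded, and changes only on a set of volume $\lesssim e$.

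By (B), $\vol(G)\le\vol(E)+Ce$. Hence $\int_{G-O}\psi_1\lesssim e$. Each tetrahedron of $R$ that is not adjacent to one of the $Ce$ exceptional tetrahedra contributes at least $c$ to this integral.
\end{proof}

\noindent{\it Proof of Proposition \ref{guts}.}

\medskip
\noindent{\it Step 1: the last small domain.}
Put $U_{-1}=G_\e$, and apply Lemma \ref{hull} to $U_{-1}$ and $Z_0$. Suppose that $U_{i-1}$ and its manifold $W$ are given. Let $O$ be the union of $\pi(W)$, $B_0$, and thin neighbourhoods of the geodesics of $Z_i$ and of its new triangle. A geodesic triangle has area at most $\pi$, so $\Per(O)\le\area(S)+C$. Let $U_i\supset O$ minimize
$$\Per(U_i)+\lambda\int_{U_i}\psi.$$
If $U_i$ is small, it spans $Z_i$, and we apply Lemma \ref{hull} again. By hypothesis there is a first $i\le n$ for which $U_i$ is not small. From now on $U=U_i$ and $U^-=U_{i-1}$, and $W,S,O$ are those used to define $U$. Thus $\pi(W)\subset U^-$, and the groups $H_v$ are subgroups of the groups of $U^-$.

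\medskip
\noindent{\it Step 2: area.}
Put $e=\area(S)-\area(\d G)+C_1$, with $C_1$ a large constant. Comparing $U$ with $O$, and using Lemma \ref{deep}, we get $e\ge1$ and
\begin{equation}\label{excess}
c\Per(U;\{d\ge\delta\})+\lambda\int_{U-O}\psi\le e.
\end{equation}
Every set between $O$ and $U$ has perimeter at least $\Per(U)\ge\area(\d G)-1$. Applying this to $O\cup(U\cap\{\psi^2>t\})$ gives
$$\area(S\cap\{\psi^2>t\})\le Ce+\area\big(\{\psi^2=t\}\cap(U-O)\big).$$
Integrate over $t\in[0,1]$. By the coarea formula, the bound $|\nabla\psi^2|\le C\psi$ and (\ref{excess}), we obtain $\int_S\psi^2\le Ce/\lambda$, with $C$ independent of $\lambda$. Lemma \ref{hull} now gives $e\le4\pi\chi(G,F)+Cj+C\lambda e$. We fix $\lambda$ so small that
\begin{equation}\label{ebound}
e\lesssim\chi(G,F)+Cj,\qquad\area(S\cap\{d\ge2\delta\})\lesssim e.
\end{equation}
It remains to show that $m(G,F)+b\lesssim e+j$.

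\medskip
\noindent{\it Step 3: good tetrahedra.}
All but $Ce$ tetrahedra satisfy $\area(S\cap\Omega_\sigma)<\eta$. For these, $\Omega_\sigma-S$ has a main component of nearly full volume, over which $\pi$ has constant degree $\deg\sigma$. Tetrahedra of this kind that meet have the same degree. By Lemma \ref{full} and (\ref{excess}), $\deg\sigma\ge1$ with at most $Ce$ exceptions.

Let $\sigma$ have positive degree, and let $T$ be a face of $\sigma$ at depth $3\delta$ from $F$. The {\it box\/} of $T$ is the union of the perpendicular segments from $T$ to $\d G_\e$. Call it {\it crowded\/} if $S$ has area at least $\frac32\area(T)$ in it. Adding a crowded box to $O$ lowers the functional of Step 1 by at least $c$, because $\delta$ and $\eta$ are small. These gains add up, and by Lemma \ref{deep} their sum is at most $e$. So there are $\lesssim e$ crowded boxes.

Each of these segments meets $S$ beyond $F$, on the sheet of $W$ containing the lift of $F$. If the box is not crowded, a definite proportion of them meet $S$ nowhere else. Then $\deg\sigma=1$, and one of the segments lifts to a path from the lift of $F$ to the sheet over the main component.

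Call $\sigma$ {\it good\/} if it is not one of the exceptions above and has no crowded box. Let $Q$ be the complement of $U^-$. By (E2), $Q$ misses the $\delta/2$-neighbourhood of each good tetrahedron. Moreover, in a ball of radius $\tau/2$ centred in a good tetrahedron or in the adjacent collar of $\d G$, the set $Q\cap G_\e$ has volume much smaller than $\tau^3$. By (E2) again:
\begin{itemize}
\item[($*$)] every point of $Q$ in such a collar can be joined within $Q$, in a ball of radius $\tau/2$, to the outside of $G_\e$.
\end{itemize}
No such path crosses $F$, so the boxes of good tetrahedra lie in $U^-$.

\medskip
\noindent{\it Step 4: thin parts.}
Consider a thin part whose wall meets only good tetrahedra. If it is an interior tube, a half-tube on $F$, or a slab with both faces in $F$, then it lies in $U^-$. For otherwise the distance from its axis would have an interior maximum on $\overline Q$. At that point $\d U^-$ would have mean curvature at most $-2$, contrary to (E1).

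Call any other such slab {\it pierced\/} if $Q$ contains a path in it joining the outside, or the collar of the wall, on one face to that on the other. By ($*$) the path extends in $Q$ to an arc crossing $G_\e$. So both faces of a pierced slab lie outside $F$.

If the slab is not pierced, its middle totally geodesic disc lies in $U^-$. To see this, let $Q_1$ be the part of $Q$ in the slab that is connected to the first face. Let $P$ be the plane orthogonal to the axis at one quarter of its length from that face. Surfaces at distance greater than $\lambda$ from $P$ have mean curvature greater than $\lambda$. So the maximum principle confines $Q_1$ to the $\lambda$-neighbourhood of the half-space behind $P$. Hence $Q_1$ could cross the middle disc only where the slab has thickness at most $C\lambda<\delta$. There $\d U^-$ is mean-convex, and the maximum principle for the signed distance from the middle plane excludes a crossing. The same holds for the other face. Components of $Q$ enclosed in the slab are excluded as for tubes. If one face lies in $F$, the whole half of the slab on that side lies in $U^-$.

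\medskip
\noindent{\it Step 5: a submanifold carried by $W$.}
Truncate the cusps of $G$ inside $B_0$, and let $\d_+G$ be the closure of $\d G-F$. A spine of $G$ relative to $F$ is formed by $F$, the simplices of $G_1$, the boxes, and the following cells:
\begin{itemize}
\item[--] a 2-cell and a 3-cell for each interior tube and each half-tube on $F$;
\item[--] the middle disc of each slab, and each half-slab adjacent to $F$.
\end{itemize}
The complement of this spine is a collar of $\d_+G$.

Let $D$ be a regular neighbourhood of $F$, the good tetrahedra, their boxes, and the cells of the unpierced thin parts considered in Step 4. Then $D\subset U^-$. If $p$ is the number of pierced slabs, $D$ omits $\lesssim e+p$ cells. So $B=\overline{G-D}$ is obtained from $\d_+G\times I$ by attaching $\lesssim e+p$ handles.

Choose a point in the main component of each good tetrahedron. Points in adjacent tetrahedra can be joined, near these tetrahedra, by paths missing $S$. These paths, the segments found in Step 3, and $F$ generate the fundamental groupoid of $D$. The paths lift to $W$ with the degree of their tetrahedra, and the degree is one next to $F$. Therefore:
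\begin{itemize}
\item[($**$)] in $\pi_1(U^-)$, the groupoid of a component of $D$ meeting $F$ maps into that of some $F_v\cup\Gamma_v$, compatibly with $F$. The group of any other component has a subgroup of finite index mapping into a conjugate of some $H_v$.
\end{itemize}

If a cusp with both sides in $F$ had only good tetrahedra along its wall, then $D$ would contain an annulus joining two different ends of $F$. By ($**$) these ends would be homotopic in $F_v\cup\Gamma_v$, which is impossible. Hence $b\lesssim e$.

Next we bound $p$. Let $G^-$ be obtained from $G_\e$ by drilling the $p$ piercing arcs, so that $U^-\subset G^-$. With rational coefficients,
$$\dim H_1(G^-,F)\ge p-\chi(G,F).$$
A slab minus its arc has the homology of its wall, so $\dim H_1(G^-,D)\lesssim e$. By ($**$), the image of $H_1(D,F)$ in $H_1(G^-,F)$ lies in that of $\bigoplus_vH_1(F_v\cup\Gamma_v,F_v)$, which has dimension $\lesssim j$. Finally $\chi(G,F)\lesssim e+j$. Indeed, we may enlarge $e$ to $\max\{e,\chi(G,F)\}$ without affecting (\ref{ebound}) or the estimates above. Thus $p\lesssim e+j$.

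\medskip
\noindent{\it Step 6: compression.}
Compress the frontier of $D$ inside $U^-\cap G$ until it consists of incompressible surfaces and spheres. Each compression either attaches a 2-handle to $B$ or cuts $B$ along a disc. By (A), the final $B$ is still obtained from $\d_+G\times I$ using $\lesssim e+j$ 1-handles. Dually, $D$ is cut along a disc or gains a 2-handle in $U^-$, so ($**$) is preserved.

The manifold $U^-$ is irreducible, since it carries a negatively curved metric. Add to $D$ the balls bounded by frontier spheres; this only removes components of $B$. Each component $D_0$ of $D$ is now irreducible and $\pi_1$-injective in $U^-$, and its frontier is incompressible or a sphere. So $\pi_1(D_0)$ does not split freely relative to $F\cap D_0$.

By ($**$) and Kurosh's theorem, $D_0$ is a ball, a collar of a component of $F$, or a product parallel to a closed component of $F$. So every component of $G$ is homeomorphic, after removing balls, to a component of $B$, compatibly with $\d_+G$. Hence $G$ is built on $\d_+G\times I$ with $\lesssim e+j$ 1-handles. That is, $m(G,F)\lesssim e+j$. Together with (\ref{ebound}) and $b\lesssim e$, this proves the statement.
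\hfill$\square$

\end{document}
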